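\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\HP}{\mathbb R^2_+}
\newcommand{\len}{\operatorname{length}}

\begin{document}
\title{\Large Double exponential perimeter growth for smooth vortex patches\\
in the half cylinder and the half plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Choi, Jeong and Lim found a smooth vortex patch in the half cylinder whose perimeter grows at least linearly under the Euler flow. We show that the perimeter of a smooth patch can grow double exponentially for all time. In the half cylinder we obtain this for two disjoint patches of opposite signs. In the half plane we obtain it for a single simply connected patch, with no symmetry, so the double exponential form of the known upper bound cannot be improved there. The patches enclose infinitely many small pockets against the wall, and a hyperbolic flow stretches double exponentially many of them. For the single patch, symmetry is replaced by the stability of the Sadovskii vortex and a Lyapunov functional for the vorticity ahead of its front.
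\end{abstract}

\section{Introduction}

We study the two-dimensional Euler equations
\begin{equation}\label{euler}
\partial_t\omega+u\cdot\nabla\omega=0,\qquad \omega|_{t=0}=\omega_0,
\end{equation}
in the half cylinder $S_+=\mathbb T\times\R_{>0}$, $\mathbb T=\R/2\pi\mathbb Z$, and in the half plane $\HP=\R\times\R_{>0}$. Points are written $z=(x,y)=x+iy$, and the boundary $\{y=0\}$ is called the wall. (In the notation of \cite{CJL}, $x=x_2$ and $y=x_1$.) The velocity is tangent to the wall and is given by the Biot--Savart law of Section 2.1. Bounded data with bounded support have a unique global weak solution; see \cite{Yu}, and \cite{BD,CJL} for the cylinder. The velocity is bounded, continuous and log-Lipschitz in space. Its flow $\Phi_t$ consists of area-preserving homeomorphisms of the closed domain, and it transports $\omega$.

By a \emph{smooth patch} we mean a bounded open set $\Omega_0$ whose boundary is one simple closed $C^\infty$ curve. As in \cite{CJL,KL,KRYZ}, this curve may touch the wall. We put $\Omega_t=\Phi_t(\Omega_0)$ and ask how fast the length of $\partial\Omega_t$ can grow.

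\subsection{Main results}

Choi--Jeong--Lim \cite[Theorem 1.3]{CJL} constructed a smooth patch in $S_+$ with $\len(\partial\Omega_0)\le20$ and $\len(\partial\Omega_t)\ge t/4$. To our knowledge, no lower bound faster than linear has been proved for the perimeter of a smooth Euler patch as $t\to\infty$, whatever the number and the signs of the patches. Our first theorem gives a double exponential one in the same domain.

\begin{thm}\label{thm_cyl}
There are a constant $C>0$ and a smooth patch $\Omega_0\subset S_+$, with $\overline{\Omega_0}\subset(-1,0)\times[0,1)$ and $\len(\partial\Omega_0)\le20$, for which the following holds. If $\Omega_0'$ is the mirror image of $\Omega_0$ under $x\mapsto-x$, then the solution of \eqref{euler} with $\omega_0=1_{\Omega_0}-1_{\Omega_0'}$ satisfies
\[
\len(\partial\Omega_t)\ge\frac1C\exp\Big(\frac{e^{2t/\pi}}{1+t}\Big)\qquad\text{for all }t\ge0.
\]
\end{thm}

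In the half plane we need neither the second patch nor the symmetry.

\begin{thm}\label{thm_one}
There are a constant $C>0$ and a smooth patch $\Omega_0\subset\HP$ with $\len(\partial\Omega_0)\le20$ such that the solution of \eqref{euler} with $\omega_0=1_{\Omega_0}$ satisfies
\[
\len(\partial\Omega_t)\ge\frac1C\exp\Big(\frac{e^{t/\pi}}{1+t}\Big)\qquad\text{for all }t\ge0.
\]
\end{thm}

\begin{rmk}[Sharpness]
Kiselev--Ryzhik--Yao--Zlato\v s \cite{KRYZ} proved that $C^{1,\gamma}$ patches in $\HP$ stay $C^{1,\gamma}$. For a single patch their estimates give $\|\nabla u(t)\|_{L^\infty}\le Ce^{Ct}$, hence $\len(\partial\Omega_t)\le\exp(Ce^{Ct})$. For the patch of Theorem \ref{thm_one}, $\ln\ln\len(\partial\Omega_t)$ is therefore comparable to $t$ for large $t$, which is the largest possible order. We do not claim that the constants $1/\pi$ and $2/\pi$ are optimal. For regularity of patches in $S_+$, see the discussion in \cite{CJL}. Our lower bounds do not use persistence of regularity.
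\end{rmk}

\begin{rmk}[What is not proved]
The example of \cite{CJL} is a single patch in $S_+$. Theorem \ref{thm_cyl} keeps the domain and adds a mirror patch, while Theorem \ref{thm_one} keeps the single patch and changes the domain. We do not obtain superlinear growth for a single patch in $S_+$. Our proof needs the fluid arriving from ahead of the patch to be irrotational, and in $S_+$ vorticity shed at the rear can return from ahead.
\end{rmk}

Global regularity of patches in $\R^2$, with a double exponential upper bound, is due to Chemin \cite{Ch} and Bertozzi--Constantin \cite{BC}. Choi--Jeong \cite{CJ} proved linear perimeter growth on long finite time intervals. After \cite{CJL}, linear growth for all time was obtained in $\R^2$ by Drivas--Elgindi--Jeong \cite{DEJ}, and then by Brownfield \cite{Br} for a simply connected patch. Fan--Guo--Luo \cite{FGL} recently found patches whose diameter increases by an arbitrarily large factor in finite time.

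Double exponential growth is known for pointwise quantities. Kiselev--\v Sver\'ak \cite{KS} proved it for the vorticity gradient in a disc, and Zlato\v s \cite{Zl} reached the maximal rate in the half plane; see Chen--Zhang \cite{CZ} for the whole plane. The closest result for patches is that of Kiselev--Li \cite{KL}, who obtained double exponential growth of the \emph{curvature} of an odd pair of patches in a disc. The constructions in \cite{KS,Zl,KL} use odd symmetry, and the sharp front they produce does not by itself make any curve long.

\subsection{Key ideas}

Seen from a particle on the wall, the velocity at distance $e^{-s}$ is close to a hyperbolic field $\lambda(t,s)(-x,y)$. Positive vorticity behind the particle ($x<0$) increases the strain $\lambda$, and positive vorticity ahead of it decreases $\lambda$. This is a version of the key lemma of \cite{KS}. From \cite{KS} we also take the idea of following a region filled with vorticity between two moving scales. As in \cite{Zl}, we need the region to fill out almost a whole quadrant in order to reach the maximal rate.

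To turn compression into length, we let $\partial\Omega_0$ leave the wall and return to it infinitely often. That a curve oscillating about a stable manifold gains length quickly is familiar from Yomdin's examples in smooth dynamics \cite{Yo}. Here the pockets between the curve and the wall keep their area while they are squeezed horizontally, so they have to rise. Smoothness forces the number of pockets of height $h$ to be $h^{-o(1)}$, so they must rise through almost all scales between $h$ and $1$. We get this from a rigidity property: if one scale is compressed at the maximal rate, the strain is nearly maximal at the larger scales too, on suitable time intervals.

All this requires that the negative part of the strain be of lower order. For an odd pair this is automatic. For a single patch we place the particle at the front of a Sadovskii vortex, a travelling patch attached to the wall \cite{CJS,HT}. Its stability \cite{ACJSW} gives a large strain at one fixed scale for all time, but says nothing about much smaller scales. There the patch may lean over the particle, and small negative contributions from unboundedly many scales could add up. We exclude this with a Lyapunov functional. Its source term is summable over the scales thanks to a bilinear estimate for the Cauchy kernel that has no logarithmic loss.

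\subsection*{Organization of the paper}

Section 2 contains the estimates on the velocity. In Section 3 we prove a general criterion for perimeter growth and deduce Theorem \ref{thm_cyl}. In Section 4 we verify the criterion near a Sadovskii vortex and prove Theorem \ref{thm_one}.

\section{The velocity near the wall}

\subsection{The Biot--Savart law}

In $\HP$ we have $u=(\partial_y\psi,-\partial_x\psi)$, where, with $\zeta=(x',y')$,
\[
\psi(z)=\int_{\HP}G(z,\zeta)\omega(\zeta)\,d\zeta,\qquad
G(z,\zeta)=\frac1{4\pi}\ln\Big(1+\frac{4yy'}{|z-\zeta|^2}\Big).
\]
Here and below $dz$ and $d\zeta$ denote area measure. Equivalently,
\begin{equation}\label{BS}
(u_1-iu_2)(z)=\frac1{2\pi i}\int_{\HP}\Big(\frac1{z-\zeta}-\frac1{z-\bar\zeta}\Big)\omega(\zeta)\,d\zeta .
\end{equation}
The sum of $G(z,\zeta+2\pi n)$ over $n\in\mathbb Z$ equals
\[
\frac1{4\pi}\ln\frac{\cosh(y+y')-\cos(x-x')}{\cosh(y-y')-\cos(x-x')},
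\]
which is the Green function of $S_+$ used in \cite{CJL}. We therefore regard a solution in $S_+$ as a periodic solution in $\HP$, for which \eqref{BS} holds. In that case $\|\omega\|_{L^1}$ is taken over one period. We always assume $|\omega|\le1$, and we set
\[
\nu=1\ \text{ if }\omega\ge0,\qquad \nu=2\ \text{ otherwise},\qquad c=\nu/\pi .
\]
The letter $c$ has no other meaning in this paper.

\subsection{The strain}

Let $\kappa(z)=\frac2\pi|xy|\,|z|^{-4}$. For a point $q$ of the wall and $s\in\R$, define
\[
\lambda_q(s)=-\int_{\{z\in\HP:\ |z|>e^{-s}\}}\operatorname{sgn}(x)\,\kappa(z)\,\omega(q+z)\,dz .
\]
The integral of $\kappa$ over the part of $\{e^{-s'}<|z|<e^{-s}\}$ in one quadrant is $(s'-s)/\pi$. Also $\kappa\le|z|^{-2}$. Hence, in both domains,
\begin{equation}\label{lip}
|\lambda_q(s)-\lambda_q(s')|\le c|s-s'|\quad(s,s'\in\R),\qquad
|\lambda_q(s)|\le C\|\omega\|_{L^1}\quad(s\le0).
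\end{equation}

\begin{lem}\label{lem_key}
There is an absolute constant $C_0$ such that, for $z\neq0$ in $\overline{\HP}$ and $s=\ln(1/|z|)$,
\begin{equation}\label{key}
u(q+z)-u(q)=\lambda_q(s)(-x,y)+E(z),\qquad |E(z)|\le C_0|z|.
\end{equation}
If $y>0$, then also
\begin{equation}\label{key2}
\Big|\frac{u_2(q+z)}y-\lambda_q(s)\Big|\le c\ln\frac{|z|}y+C_0 .
\end{equation}
\end{lem}

\begin{proof}
Take $q=0$, and let $\tilde\omega$ be the extension of $\omega$ that is odd in $y$. We have
\[
\frac1{z-\zeta}+\frac1\zeta=\frac z{\zeta(z-\zeta)}=-\frac z{\zeta^2}+\frac{z^2}{\zeta^2(z-\zeta)},
\qquad \frac1{2\pi i}\int_{|\zeta|>|z|}\frac{\tilde\omega(\zeta)}{\zeta^2}\,d\zeta=\lambda_0(s).
\]
So \eqref{BS} gives the identity in \eqref{key} with
\begin{equation}\label{Eformula}
(E_1-iE_2)(z)=\frac1{2\pi i}\int_{\R^2}\mathcal K(z,\zeta)\tilde\omega(\zeta)\,d\zeta,\qquad
\mathcal K=\frac{z\,1_{|\zeta|\le|z|}}{\zeta(z-\zeta)}+\frac{z^2\,1_{|\zeta|>|z|}}{\zeta^2(z-\zeta)} .
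\end{equation}
The function $\mathcal K(z,\cdot)$ is integrable, and by scaling its $L^1$ norm is a constant times $|z|$. This proves \eqref{key}.

Now let $q'=(x,0)$. By \eqref{key} with centre $q'$, we have $u_2(z)/y=\lambda_{q'}(\ln(1/y))+O(1)$. Computing $u_2(x,|z|)$ from \eqref{key} with each of the centres $q'$ and $0$ gives $\lambda_{q'}(s)=\lambda_0(s)+O(1)$. These two facts and \eqref{lip} yield \eqref{key2}, after increasing $C_0$.
\end{proof}

\subsection{A weighted estimate for the remainder}

This subsection is needed only for Theorem \ref{thm_one}. It shows that $E$ is small on average when the vorticity lies near the axes, where $\kappa$ vanishes.

\begin{lem}\label{lem_bil}
If $g,h:\R^2\to\mathbb C$ have bounded support and $|g|,|h|\le1$, then
\[
\Big|\iint\frac{g(z)h(\zeta)}{z-\zeta}\,dz\,d\zeta\Big|\le C\Big(\int|x||g|\,dz\Big)^{1/2}\Big(\int|x||h|\,dz\Big)^{1/2}.
\]
The same holds with the weight $|y|$ in both factors.
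\end{lem}

\begin{proof}
For $j\in\mathbb Z$ let $g_j,h_j$ be the restrictions of $g,h$ to $\{2^j\le|x|<2^{j+1}\}$. Put $a_j=\int|x||g_j|$, $b_j=\int|x||h_j|$, $a=\sum a_j$ and $b=\sum b_j$. Let $I_{jk}$ be the double integral for the pair $g_j,h_k$. For real $d\ne0$, the kernel $y\mapsto1/(d+iy)$ is a combination of a Poisson kernel and a conjugate Poisson kernel. By M.~Riesz's theorem, convolution with it is bounded on $L^p(\R)$ for $1<p<\infty$, uniformly in $d$. Thus
\[
|I_{jk}|\le C_p\int\|g_j(x,\cdot)\|_{L^p}\,dx\int\|h_k(x',\cdot)\|_{L^{p'}}\,dx' .
\]
Since $|g|\le1$, H\"older's inequality bounds the first integral by $C2^{j/p'}(2^{-j}a_j)^{1/p}$, and the second is treated alike. Taking $p=3$ and $p=3/2$,
\[
|I_{jk}|\le C\min\big\{2^{(j-k)/3}a_j^{1/3}b_k^{2/3},\ 2^{(k-j)/3}a_j^{2/3}b_k^{1/3}\big\}.
\]
By H\"older's inequality, the sum over $j-k=n$ is at most $C\min\{2^{n/3}a^{1/3}b^{2/3},2^{-n/3}a^{2/3}b^{1/3}\}$. The sum over $n$ splits into two geometric series, each at most $C(ab)^{1/2}$. A rotation gives the last assertion.
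\end{proof}

Take $q=0$ and $0\le\omega\le1$. For $j\in\mathbb Z$ put
\begin{equation}\label{sigma}
\mathcal R_j=\{z\in\HP:2^{-j-1}\le|z|<2^{-j}\},\qquad
\sigma_j=\int_{\mathcal R_j}\kappa\omega\,dz\le1,\qquad
\sigma_j^*=\sum_{k\in\mathbb Z}2^{-|j-k|}\sigma_k .
\end{equation}

\begin{lem}\label{lem_E}
If $0\le g\le1$, then
\[
\int_{\mathcal R_j}\frac{|E|}{|z|^3}\,g\,dz\le C\Big(\int_{\mathcal R_j}\kappa g\,dz\Big)^{1/2}(\sigma_j^*)^{1/2}.
\]
\end{lem}

\begin{proof}
By scaling we may assume that $j=0$ and that $g$ vanishes outside $\mathcal R_0$. For $\tau>0$ the set $\mathcal R_0\cap\{\kappa<\tau\}$ has area at most $C\tau$, so $\int g\le C\tau+\tau^{-1}\int\kappa g$. Optimizing in $\tau$, and applying the same argument to $\omega$ on $\mathcal R_k$ after rescaling, we find
\begin{equation}\label{mass}
\int g\,dz\le C\Big(\int\kappa g\,dz\Big)^{1/2},\qquad \int_{\mathcal R_k}\omega\,dz\le C4^{-k}\sigma_k^{1/2}.
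\end{equation}
Let $z\in\mathcal R_0$, and let $\zeta$ or $\bar\zeta$ lie in $\mathcal R_k$. Then $|\mathcal K|\le C2^k$ if $k\ge2$, $|\mathcal K|\le C8^k$ if $k\le-2$, and $\mathcal K=(z-\zeta)^{-1}+O(1)$ if $|k|\le1$. With $h=\tilde\omega1_{\{1/4\le|\zeta|<2\}}$, \eqref{Eformula} gives
\[
|E(z)|\le C\sum_k2^{-|k|}\sigma_k^{1/2}+\Big|\int\frac{h(\zeta)}{z-\zeta}\,d\zeta\Big| .
\]
The sum is at most $C(\sigma_0^*)^{1/2}$, so \eqref{mass} takes care of it. The integral of the last term against $g$ equals $\iint g_*(z)h(\zeta)(z-\zeta)^{-1}$ for some $g_*$ with $|g_*|=g$.

Consider the part of $g_*$ in $\{|x|\le y\}$, where $|x|\le C\kappa(z)$. For the part of $h$ in $\{|x'|\le2|y'|\}$ we have $|x'|\le C\kappa(\zeta)$, and Lemma \ref{lem_bil} gives the required bound. For the rest of $h$ the kernel is bounded, and \eqref{mass} suffices. The part of $g_*$ in $\{|x|>y\}$ is handled by interchanging the coordinates.
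\end{proof}

\section{Perimeter growth}

\subsection{The comb and the growth criterion}

Let $p(t)=\Phi_t(0)$, which stays on the wall. From now on positions at time $t$ are measured from $p(t)$, unless we say otherwise. In this frame particles move with the velocity $v(t,z)=u(t,p(t)+z)-u(t,p(t))$. We write $\lambda(t,s)$ for the strain at $p(t)$ and often omit $t$. Define
\[
P(t,s)=\int_{\{x<0,\ e^{-s}<|z|<1\}}\kappa\omega\,dz,\qquad
N(t,s)=\int_{\{x>0,\ e^{-s}<|z|<1\}}\kappa\omega\,dz .
\]
Both vanish for $s\le0$, and
\begin{equation}\label{PN}
\lambda(t,s)=\lambda(t,0)+P(t,s)-N(t,s)\qquad(s\ge0).
\end{equation}

\begin{defn}
A solution satisfies $(H_K)$ if, for all $t\ge0$, $\omega(t)\ge0$ on $\{x<0,\ |z|<1\}$ and
\[
|\lambda(t,s)-\nu P(t,s)|\le K\big(1+P(t,s)\big)^{1/2}\qquad\text{for all }s\in\R .
\]
\end{defn}

By \eqref{lip}, this implies, with $C=C(K)$ and $s_+=\max\{s,0\}$,
\begin{equation}\label{lambdabounds}
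-C\le\tfrac\nu2P(s)-C\le\lambda(s)\le cs_++C .
\end{equation}

Next we describe the patch near the origin. Fix $\varphi\in C^\infty(\R)$ with $0<\varphi\le1$ on $(0,1)$ and $\varphi=0$ elsewhere. Given $\alpha_0\ge16$, let $a=e^{-\alpha_0}$ and $b=e^{-\alpha_0/2}$. For integers $j\ge3$ put
\[
I_j=(-a+2^{-j}a,\,-a+2^{1-j}a),\qquad h_j=a\exp(-e^{cj}),\qquad
k_j=\Big\lceil\exp\frac{e^{cj}}{(\ln j)^{1/3}}\Big\rceil .
\]
Divide $I_j$ into $k_j$ equal intervals. On each of them, say $(x_0,x_0+d)$, let $f(x)=h_j\varphi((x-x_0)/d)$. Let $f=0$ elsewhere. For every $n$ we have $h_j(2^jk_j/a)^n\to0$ as $j\to\infty$. So all derivatives of $f$ tend to zero at $-a$, and $f\in C^\infty(\R)$. Also $\int|f'|\le C\sum k_jh_j\le Ca$. The $k_j$ components of $\{x\in I_j,\ 0<y<f(x)\}$ are the \emph{pockets of generation $j$}.

We say that $\Omega_0$ \emph{has a comb of depth $\alpha_0$} if it coincides with $\{y>f(x)\}$ in the rectangle $(-b,-a/2)\times(0,b)$.

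\begin{prop}\label{prop_crit}
For every $K$ there is $\alpha_*(K)\ge16$ with the following property. Suppose that a solution satisfies $(H_K)$, and that $\omega_0=1$ on a smooth patch $\Omega_0$ with a comb of depth $\alpha_0\ge\alpha_*(K)$. Then $\len(\partial\Omega_t)\ge\exp(e^{ct}/t)$ for all sufficiently large $t$.
\end{prop}

The proof occupies the next two subsections.

\subsection{Compression at the maximal rate}

\begin{lem}\label{lem_window}
There are constants $M$ and $\alpha_*$, depending only on $K$, such that the following holds. Assume $(H_K)$, $\alpha_0\ge\alpha_*$, and $\omega_0=1$ on $(-b,-a)\times(0,b)$. Then the solution of
\[
\dot\alpha=\lambda(t,\alpha)-M\sqrt\alpha,\qquad\alpha(0)=\alpha_0,
\]
is global, and $e^{-ct}\alpha(t)$ is non-increasing and at least $\alpha_0/4$. Moreover, a particle that starts with $|x|<a$ and stays in $\{0<y\le-x\}$ during $[0,t]$ satisfies $|x(t)|\le e^{-\alpha(t)}$.
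\end{lem}

\begin{proof}
Constants in this proof depend only on $K$. In the quadrant $\{x<0<y\}$ use the coordinates $\xi=\ln(1/|x|)$ and $m=y/|x|$. Then $s=\ln(1/|z|)=\xi-\frac12\ln(1+m^2)$, so $|\lambda(s)-\lambda(\xi)|\le m$. By \eqref{key}, along trajectories,
\begin{equation}\label{xim}
|\dot\xi-\lambda(\xi)|\le C_1(1+m),\qquad \dot m\ge2m\lambda(\xi)-C_1(1+m)^2
\end{equation}
with an absolute constant $C_1$. Let $\dot\beta=\lambda(t,\beta)+M$ and $\beta(0)=\alpha_0/2$, and define
\[
w=\alpha-\beta,\qquad Q(t)=\{x<0<y:\ \beta(t)+m^2<\xi<\alpha(t)\}.
\]
For large $M$, \eqref{lambdabounds} gives $\dot\beta\ge0$, and $\dot\alpha\le c\alpha$ as long as $\alpha\ge1$.

For $0\le\varrho\le w$, the set $\{\beta+m^2<\xi<\beta+\varrho\}$ lies in $Q(t)\cap\{\beta<s<\beta+\varrho\}$. In particular $\omega_0=1$ on $Q(0)$. Since $\kappa\,dz=\frac2\pi m(1+m^2)^{-2}\,d\xi\,dm$, whenever $\omega(t)=1$ on $Q(t)$ we have
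\begin{equation}\label{filled}
\nu\big(P(\beta+\varrho)-P(\beta)\big)\ge2c\int_0^\infty\frac{(\varrho-m^2)_+\,m}{(1+m^2)^2}\,dm
=c\big(\varrho-\ln(1+\varrho)\big),\qquad0\le\varrho\le w .
\end{equation}
We argue by continuity. Suppose that on $[0,T]$
\begin{equation}\label{boot}
w\ge\frac{\alpha_0}4e^{ct},\qquad
\nu\big(P(\beta+\varrho)-P(\beta)\big)\ge c\big(\varrho-\ln(1+\varrho)\big)-1\quad(0\le\varrho\le w).
\end{equation}
Both inequalities are strict at $t=0$, and $P$ is continuous in $(t,s)$. So it suffices to show that they are strict on $[0,T]$.

On the side $\xi=\beta+m^2$ of $Q(t)$ we have $\lambda(\xi)\le\lambda(\beta)+cm^2$ by \eqref{lip}, and $\lambda(\xi)\ge cm^2/4-C$ by \eqref{lambdabounds} and \eqref{boot}. Hence \eqref{xim} gives
\[
\frac d{dt}(\xi-\beta-m^2)\le cm^2+C_1(1+m)-cm^4+4Cm^2+2C_1m(1+m)^2-M .
\]
This is negative for all $m\ge0$ if $M$ is large. On the side $\xi=\alpha$ we have $m\le\sqrt\alpha$, so
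\begin{equation}\label{inner}
\frac d{dt}(\alpha-\xi)\le-M\sqrt\alpha+C_1(1+\sqrt\alpha)<0
\end{equation}
if $M>2C_1$. Fix such an $M$. The remaining side of $Q(t)$ lies on the wall. Thus no particle enters $Q(t)$, so $\omega(t)=1$ on $Q(t)$, and \eqref{filled} holds. This improves the second inequality in \eqref{boot}.

By $(H_K)$, \eqref{filled} and $P(\beta)\le P(\alpha)\le\alpha\le\alpha_0e^{ct}$,
\[
\dot w\ge cw-C\sqrt\alpha\ge cw-C\sqrt{\alpha_0}\,e^{ct/2}.
\]
Therefore $e^{-ct}w\ge\alpha_0/2-C\sqrt{\alpha_0}\ge\alpha_0/3$ if $\alpha_*$ is large. So \eqref{boot} holds for all time, and the claims about $\alpha$ follow. Finally, \eqref{inner} applies to any particle with $m\le1$ and $\xi=\alpha$. Such a particle cannot pass from $\xi>\alpha$ to $\xi<\alpha$, which is the last assertion.
\end{proof}

\subsection{Stretching of the pockets}

We now work under the hypotheses of Proposition \ref{prop_crit}. Constants may depend on $K$, $\alpha_0$ and $\varphi$, but not on the pocket or its generation. Note that $\alpha(t)\ge4e^{ct}$.

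\begin{lem}\label{lem_tip}
For large $j$, every pocket of generation $j$ contains a particle for which $\eta(t)=\ln(1/y(t))$ satisfies
\[
\eta(j)\le2e^{cj},\qquad \dot\eta\le-\lambda(t,\eta)+Ce^{3cj/4}\quad\text{for }j\le t\le5j/4 .
\]
\end{lem}

\begin{proof}
For a particle of the pocket let $s=\ln(1/|z|)$ and $D=\eta-s=\ln(|z|/y)\ge0$. Lemma \ref{lem_key} gives
\begin{equation}\label{seta}
\dot s=\lambda(s)\Big(\frac{2x^2}{|z|^2}-1\Big)+O(1),\qquad|\dot\eta+\lambda(s)|\le cD+C .
\end{equation}
By \eqref{lambdabounds}, $\dot s\le cs_++C$. Since $s(0)\le\alpha_0+1$, we get $s_+\le Ce^{ct}$, and so $-C\le\lambda(s)\le Ce^{ct}$. From \eqref{seta} we have $|\dot D+2\lambda(s)x^2/|z|^2|\le cD+C$. Hence
\begin{equation}\label{D}
-cD-Ce^{ct}\le\dot D\le cD+C .
\end{equation}

The pocket has area $2^{-j}ah_jk_j^{-1}\int\varphi$, which exceeds $\pi\exp(-2e^{cj})$ for large $j$. Area is preserved, so some particle of the pocket has $s(j)\le e^{cj}$. We follow this particle. Had it stayed in $\{0<y\le-x\}$ during $[0,j]$, Lemma \ref{lem_window} would give $s(j)\ge\alpha(j)-1>e^{cj}$. So it meets the line $y=-x$ at some time $t'\le j$, and $D(t')\le1$.

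This cannot happen early. Indeed $D(0)\ge e^{cj}-1$, and the lower bound in \eqref{D} gives $e^{ct'}D(t')\ge D(0)-Ce^{2ct'}$. Thus $t'\ge j/2-C$. The upper bound in \eqref{D} now yields
\[
D(t)\le Ce^{c(t-t')}\le Ce^{3cj/4}\qquad(j\le t\le5j/4).
\]
Both claims follow, since $\eta=s+D$ and, by \eqref{seta} and \eqref{lip}, $\dot\eta\le-\lambda(\eta)+2cD+C$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_crit}]
Let $g(t)=e^{-ct}\alpha(t)$, a non-increasing function with values in $[\alpha_0/4,\alpha_0]$. Let $T$ be large and $\tau=\lceil(2c)^{-1}\ln\ln T\rceil$, so that $e^{c\tau}$ is comparable to $\sqrt{\ln T}$. The interval $[T-\ln T,T]$ contains at least $\ln T/(2\tau)$ non-overlapping intervals $[j,j+\tau]$ with $j\in\mathbb N$. We choose one with
\begin{equation}\label{pigeon}
g(j)-g(j+\tau)\le\frac{2\alpha_0\tau}{\ln T}.
\end{equation}
Then $T\le5j/4$. Take any pocket of generation $j$ and the particle given by Lemma \ref{lem_tip}. As $\lambda\ge-C$,
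\begin{equation}\label{nofall}
\eta(t_2)\le\eta(t_1)+Cje^{3cj/4}\qquad(j\le t_1\le t_2\le T).
\end{equation}
In particular $\eta\le3e^{cj}\le\alpha$ on $[j,T]$. The Lipschitz constant in \eqref{lip} equals the growth rate of $\alpha$, and this gives
\[
\lambda(\eta)\ge\lambda(\alpha)-c(\alpha-\eta)\ge c\eta+\dot\alpha-c\alpha=c\eta+e^{ct}\dot g .
\]
So $\dot\eta\le-c\eta+e^{ct}|\dot g|+Ce^{3cj/4}$ on $[j,T]$. Integrate this over $[j,j+\tau]$, and use \eqref{nofall} on $[j+\tau,T]$. By \eqref{pigeon},
\[
\eta(T)\le2e^{cj}e^{-c\tau}+e^{c(j+\tau)}\frac{2\alpha_0\tau}{\ln T}+Cje^{3cj/4}
\le Ce^{cj}\frac{\ln\ln T}{\sqrt{\ln T}}\le\frac{e^{cj}}{2(\ln j)^{1/3}}
\]
for large $T$.

At time $T$ the pocket is bounded by a segment of the wall and an arc of $\partial\Omega_T$ with endpoints on the wall. It contains a point of height $e^{-\eta(T)}$, so the arc reaches that height and has at least that length. The $k_j$ arcs obtained in this way do not overlap. Since $j\ge T-\ln T$ and $c<1$,
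\[
\ln\len(\partial\Omega_T)\ge\frac{e^{cj}}{2(\ln j)^{1/3}}\ge\frac{e^{cT}}{2T^c(\ln T)^{1/3}}\ge\frac{e^{cT}}T
\]
for large $T$.
\end{proof}

\begin{rmk}
Only large generations were used. Finitely many of them may be deleted, which makes $f$ as small as we wish in any $C^n$ norm.
\end{rmk}

\subsection{Proof of Theorem \ref{thm_cyl}}

\begin{proof}[Proof of Theorem \ref{thm_cyl}]
Here $\nu=2$. Let $\Omega_0$ be any smooth patch with closure in $(-1,0)\times[0,1)$, and let $\omega_0=1_{\Omega_0}-1_{\Omega_0'}$. By uniqueness the solution is odd in $x$, so the lines $x\in\pi\mathbb Z$ are invariant. Hence $p(t)=0$, $\omega\ge0$ for $-\pi<x<0$, and $N=-P$. Since $\|\omega\|_{L^1}\le2$, \eqref{lip} and \eqref{PN} give $(H_K)$ with an absolute constant $K$.

Take $\alpha_0\ge\alpha_*(K)$. Let $\Omega_0$ be the region $\{-2b<x<-a/4,\ f(x)<y<2b\}$, with each of its four corners smoothly rounded within distance $a/8$. It is a smooth patch with a comb of depth $\alpha_0$. Its perimeter is $O(b)$, hence at most $20$ if $\alpha_0$ is large. Proposition \ref{prop_crit} gives the lower bound for large $t$. On bounded time intervals the diameter of $\partial\Omega_t$ is bounded below, so the bound holds for all $t\ge0$ with a suitable $C$.
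\end{proof}

\section{A single patch}

In this section the domain is $\HP$ and $0\le\omega_0\le1$, so $\nu=1$. We write $\Omega_0=\{z\in\HP:\omega_0(z)\ne0\}$ and assume that this set is bounded. Our aim is to establish $(H_K)$ with a constant $K$ that does not depend on the fine structure of $\omega_0$ behind the origin.

\subsection{The vorticity ahead of the boundary particle}

We first reduce $(H_K)$ to conditions at a single scale. Let $Z=\{z\in\HP:|z|\le1,\ x\ge y/2\}$.

\begin{prop}\label{prop_lyap}
For every $B\ge1$ there are $\Lambda_0(B)$ and $C(B)$ with the following property. Let $\Lambda\ge\Lambda_0$ and $0\notin\overline{\Omega_0}$. Assume that, in the frame of $p(t)$,
\begin{enumerate}
\item[(a)] $\Lambda\le\lambda(t,0)\le B\Lambda$ for all $t\ge0$;
\item[(b)] $\Omega_t$ does not meet the arc $Z\cap\{|z|=1\}$ for any $t\ge0$;
\item[(c)] $\Omega_0\cap Z=\emptyset$, and $N(0,s)\le1/2$ for all $s$.
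\end{enumerate}
Then $N(t,s)\le C(\Lambda+P(t,s))^{1/2}$ for all $t,s\ge0$.
\end{prop}

\begin{proof}
Constants depend only on $B$, and $\Lambda$ is taken large in terms of them. Let $\chi$ be smooth and non-increasing, with $\chi=1$ on $[0,1/2]$ and $\chi=0$ on $[1,\infty)$. For $0<r\le1$ define
\[
\chi_r(z)=\chi(|z|)\big(1-\chi(|z|/r)\big),\qquad\Theta(t,r)=\Lambda+\int_{\HP}\chi_r\kappa\omega\,dz .
\]
Then $\Theta$ is non-increasing in $r$ and, with $s=\ln(1/r)$,
\begin{equation}\label{Theta}
\Theta(t,r)=\Lambda+P(t,s)+N(t,s)+O(1),\qquad|r\partial_r\Theta|\le C .
\end{equation}
For an exponent $\theta\in(0,1/2]$ to be fixed in Step 3, let
\[
J(t)=\int_{\{x>0\}}\chi(|z|)\,\Theta(t,|z|)^{-\theta}\kappa(z)\,\omega(t,z)\,dz .
\]
On bounded time intervals the support of $\omega$ stays away from the origin. There the functions $\kappa$ and $\kappa1_{\{x>0\}}$ are Lipschitz. So $\Theta$ and $J$ are locally Lipschitz and can be differentiated by following particles. By (c), $J(0)\le1/2$. We assume that $J\le1$ on $[0,T]$ and show that $J\le1/2$ there.

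\smallskip
\emph{Step 1: the strain is large at all small scales.}
From $J\le1$ and the monotonicity of $\Theta$,
\begin{equation}\label{NTheta}
N(t,s)\le C+\Theta(t,r)^{1/2}.
\end{equation}
Together with \eqref{PN}, \eqref{Theta} and (a), this gives
\begin{equation}\label{compare}
\tfrac12\Theta(t,r)\le\lambda(t,s)\le C\Theta(t,r)\qquad(0<r\le1).
\end{equation}
On the segment $x=y/2$, $0<|z|\le1$, \eqref{key} now shows that $v_1-v_2/2=-\lambda y+O(y)<0$. So no particle enters $Z$ through this segment. By (b) and (c), $\Omega_t\cap Z=\emptyset$ on $[0,T]$.

\smallskip
\emph{Step 2: $|\partial_t\Theta|\le C\Theta^2$.}
We have $\partial_t\Theta(t,r)=\int v\cdot\nabla(\chi_r\kappa)\,\omega\,dz$, and the integrand is supported in $r/2\le|z|\le1$. The field $(-x,y)$ preserves $xy$, so
\begin{equation}\label{kappaflow}
(-x,y)\cdot\nabla\kappa=-4\,\frac{y^2-x^2}{|z|^2}\,\kappa .
\end{equation}
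Thus $|(-x,y)\cdot\nabla(\chi_r\kappa)|\le C\kappa$. By \eqref{compare} and \eqref{Theta}, the hyperbolic part of $v$ contributes at most $C\Theta(t,r)^2$. For the remainder $E$ we use $|\nabla(\chi_r\kappa)|\le C|z|^{-3}$ and Lemma \ref{lem_E} with $g=\omega$. With the notation \eqref{sigma} and $j_1=\lceil\log_2(1/r)\rceil$, its contribution is at most
\[
C\sum_{j=0}^{j_1}\sigma_j^*\le C+C\sum_{j=0}^{j_1}\sigma_j\le C\Theta(t,r).
\]

\smallskip
\emph{Step 3: the inequality for $J$.}
Consider a particle of $\Omega_t$ with $x>0$ and $r=|z|<1$. By Step 1, $x<y/2$, so $(y^2-x^2)/r^2\ge3/5$. From \eqref{key}, \eqref{compare} and \eqref{kappaflow},
\[
0\le\dot r/r\le C\Theta,\qquad\frac d{dt}\kappa\le-\Theta\kappa+C|E|r^{-3}.
\]
So $\chi(r)$ does not increase, and $|\frac d{dt}\Theta(t,r(t))|\le C\Theta^2$ by Step 2 and \eqref{Theta}. None of these constants depends on $\theta$. We can therefore fix $\theta=\theta(B)$ so small that
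\[
\frac d{dt}\big(\chi\Theta^{-\theta}\kappa\big)\le\chi\Big(-\frac12\Theta^{1-\theta}\kappa+C\Theta^{-\theta}|E|r^{-3}\Big).
\]
Put $\Theta_j=\Theta(t,2^{-j})$ and $n_j=\int_{\mathcal R_j\cap\{x>0\}}\kappa\omega\,dz$. On $\mathcal R_j$ we have $\Theta\ge\Theta_j\ge\Lambda$, and $\chi=1$ if $j\ge1$. Integrate over the particles and apply Lemma \ref{lem_E} with $g=\omega1_{\{x>0\}}$. The error from $\mathcal R_0$ is bounded, so for almost every $t$
\[
\dot J\le-\frac\Lambda4J+C+\sum_{j\ge1}\Big(-\frac14\Theta_j^{1-\theta}n_j+C\Theta_j^{-\theta}(n_j\sigma_j^*)^{1/2}\Big)
\le-\frac\Lambda4J+C+C\sum_{j\ge1}\frac{\sigma_j^*}{\Theta_j^{1+\theta}} .
\]
By \eqref{Theta}, for $j,k\ge0$ we have $\Theta_k\le C(1+|j-k|)\Theta_j$ and $\Theta_k\ge1+\sigma_0+\dots+\sigma_k$. The terms of $\sigma_j^*$ with $k<0$ have a bounded sum over $j\ge1$. Hence
\[
\sum_{j\ge1}\frac{\sigma_j^*}{\Theta_j^{1+\theta}}
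\le C+C\sum_{k\ge0}\frac{\sigma_k}{(1+\sigma_0+\dots+\sigma_k)^{1+\theta}}
\le C+C\int_1^\infty\frac{d\tau}{\tau^{1+\theta}}\le C .
\]
Thus $\dot J\le-\Lambda J/4+C$, which gives $J\le1/2$ on $[0,T]$ when $\Lambda\ge8C$.

By continuity, $J\le1/2$ for all time. So \eqref{NTheta} always holds, and by \eqref{Theta} we get $N\le C+(\Lambda+P+N)^{1/2}$. This implies the proposition.
\end{proof}

\subsection{The front of a Sadovskii patch}

For a set $A$, let $\psi_A$ and $u_A$ be the stream function and the velocity of $1_A$. We use the following result of Abe--Choi--Jeong--Sim--Woo. The sets in it are energy maximizers at fixed impulse, first constructed in \cite{CJS}. We do not need them to be unique.

\begin{thm}[{\cite[Theorems 1.2 and 1.3, Remark 1.5, Section 1.4]{ACJSW}}]\label{thm_sad}
There are $W,r_*>0$ and a non-empty family $\mathcal A$ of bounded open subsets of $\HP$, invariant under horizontal translations, with the following properties.
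\begin{enumerate}
\item[(i)] Every $A\in\mathcal A$ satisfies $\int_Ay\,dz=1$ and $A=\{\psi_A>Wy\}$, and $1_A(x-Wt,y)$ solves \eqref{euler}. Its closure contains a half disc of radius $r_*$ centred on the wall. After a translation, $A=\{|x|<l(y)\}$ for some function $l\ge0$.
\item[(ii)] For every $\varepsilon>0$ there is $\delta>0$ such that, if $0\le\omega_0\le1$ has bounded support and $\inf_{A\in\mathcal A}\int(1+y)|\omega_0-1_A|\,dz<\delta$, then $\inf_{A\in\mathcal A}\int(1+y)|\omega(t)-1_A|\,dz<\varepsilon$ for all $t\ge0$.
\end{enumerate}
\end{thm}

Let $U_A(x)=u_{A,1}(x,0)$. The next lemma shows that $\{U_A>W\}$ is a bounded interval. We call its right endpoint the \emph{front} of $A$. Let $\mathcal A_0$ consist of the members of $\mathcal A$ with front at the origin. For these, $\lambda_A$ denotes the strain of $1_A$ at the origin.

\begin{lem}\label{lem_front}
For $A\in\mathcal A$, the set $\{U_A>W\}$ is a non-empty bounded open interval. There are $\gamma,\rho_0\in(0,1)$ and $R,C\ge1$ such that every $A\in\mathcal A_0$ has the following properties.
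\begin{enumerate}
\item[(i)] $A\subset\{|z|<R\}$, $|u_A|\le C$, and $|u_A|\le W/2$ for $|z|\ge R$.
\item[(ii)] For $x\ge0$, $U_A$ is decreasing and $u_{A,2}(z)\ge C^{-1}y(1+|z|)^{-4}$.
\item[(iii)] $W-U_A(x)<C_0y$ for $(x,y)\in A$.
\item[(iv)] $\gamma s\le\lambda_A(s)\le s$ when $e^{-s}\le\rho_0$.
\item[(v)] $(W-U_A(x))/x\ge\frac\gamma2\ln(1/|x|)\ge1$ when $0<|x|\le\rho_0$.
\end{enumerate}
\end{lem}

\begin{proof}
First centre $A$, so that $A=\{|x|<l(y)\}$. Let $B_\rho(z)$ be the disc of radius $\rho$ about $z$. By \eqref{BS} and $\int_Ay=1$,
\[
|u_A(z)|\le\frac1\pi\int_A\frac{y'\,d\zeta}{|z-\zeta||z-\bar\zeta|}\le\rho^{-2}+C|A\cap B_\rho(z)|^{1/2}\qquad(\rho>0).
\]
If $y>\rho$, then $|A\cap B_\rho(z)|\le1/(y-\rho)$. If $|x|>\rho$, every horizontal slice of $A$ that meets $B_\rho(z)$ has length at least $2(|x|-\rho)$, and therefore
\[
|A\cap B_\rho(z)|^2\le4\rho\int_{A\cap B_\rho(z)}y'\,d\zeta\le\frac{4\rho^2}{|x|-\rho}.
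\]
So $u_A$ is bounded and tends to zero at infinity, uniformly in $A$. The same is true of $\phi=\psi_A/y$, which is the average of $u_{A,1}$ over the vertical segment below $z$. This function extends continuously to the wall with $\phi(x,0)=U_A(x)$. Thus $\phi<W$ and $|u_A|\le W/2$ for $|z|\ge R_0$, with $R_0$ independent of $A$. In particular $A\subset\{|z|<R_0\}$.

Integrating over each slice, we get
\[
u_{A,2}(z)=\int_0^\infty\big[G\big(z,(l(y'),y')\big)-G\big(z,(-l(y'),y')\big)\big]\,dy' .
\]
As a function of $d=|z-\zeta|^2$, $G$ has derivative $-yy'/(\pi d(d+4yy'))$. The two values of $d$ above differ by $4xl(y')$, and $\int2l(y')y'\,dy'=1$. It follows that
\begin{equation}\label{monotone}
-\partial_x\phi=\frac{u_{A,2}}y\ge\frac{2x}{\pi(|z|+R_0)^4}\qquad(x\ge0).
\end{equation}
Integrating in $x$ and letting $y\to0$, we see that the even function $U_A$ is strictly decreasing on $[0,\infty)$, at least at this rate. Also $U_A\ge W$ on an interval of length $2r_*$, because $\phi\ge W$ on $\overline A$. Hence $\{U_A>W\}=(-\ell,\ell)$ with $r_*\le\ell\le R_0$.

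Now move the front to the origin. Properties (i) and (ii) follow from the above, and so does
\begin{equation}\label{slope}
(W-U_A(x))/x\ge1/C\qquad(0<|x|\le r_*/2).
\end{equation}
By \eqref{key} with centre $(x,0)$, we have $|u_{A,1}(x,y)-U_A(x)|\le C_0y$. Thus $|\phi(x,y)-U_A(x)|\le C_0y$, which gives (iii). With \eqref{slope}, it also gives a uniform $\gamma_0>0$ such that $A$ misses the sector $\{0<y<\gamma_0x,\ |z|<\gamma_0\}$ and contains its mirror image. We have
\[
\lambda_A(s)=\int_{\{x>0,\ |z|>e^{-s}\}}\kappa(z)\big[1_A(-x,y)-1_A(x,y)\big]\,dz .
\]
The bracket is non-negative, since the slices of $A$ are centred at $-\ell<0$, and it equals $1$ on the sector. This proves the lower bound in (iv). The upper bound follows from \eqref{lip}. Finally (v) follows from (iv) and \eqref{key} on the wall, after decreasing $\rho_0$.
\end{proof}

\subsection{Following the front}

The nearest member of $\mathcal A$ may change with time. Since the front attracts along the wall, the particle $p(t)$ follows it nevertheless.

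\begin{lem}\label{lem_follow}
For every $\varepsilon>0$ there is $\delta\in(0,1)$ with the following property. If $A_0\in\mathcal A_0$ and $\int(1+y)|\omega_0-1_{A_0}|\,dz<\delta$, then for every $t\ge0$ there is $A\in\mathcal A_0$ with
\[
\|v(t)-u_A+(W,0)\|_{L^\infty}\le\varepsilon .
\]
\end{lem}

\begin{proof}
We work in the fixed frame and identify the wall with $\R$. Let $\varepsilon_1>0$. If $\delta$ is small, Theorem \ref{thm_sad}(ii) provides $A_n\in\mathcal A$, $n\ge1$, such that $\int(1+y)|\omega(n)-1_{A_n}|\,dz<\varepsilon_1$ for all integers $n\ge0$. Let $q_n$ be the front of $A_n$, so $q_0=0$.

A vorticity $h$ with stream function $\psi_h$ and velocity $u_h$ satisfies $\|u_h\|_{L^2}^2=\int\psi_hh\le\|u_h\|_{L^\infty}\int y|h|$. Hence $\|u(n)-u_{A_n}\|_{L^2}^2\le C\varepsilon_1$. All the vorticities involved are uniformly bounded in $L^1\cap L^\infty$. So Yudovich's energy estimate \cite{Yu} keeps the two solutions close in $L^2$ for one unit of time, and their common log-Lipschitz modulus makes them uniformly close. Thus, given a small $\varepsilon_2>0$, we can choose $\varepsilon_1$ independently of $n$ so that
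\begin{equation}\label{shadow}
\|u(t)-u_{A_n}(\cdot-W(t-n))\|_{L^\infty}\le\varepsilon_2\qquad(n\le t\le n+1).
\end{equation}
Using \eqref{shadow} twice at time $n+1$, we get $|U_{A_{n+1}}-U_{A_n}(\cdot-W)|\le2\varepsilon_2$. By Lemma \ref{lem_front}(v), $U_{A_{n+1}}>W$ at $q_n+W-3\varepsilon_2$, and $U_{A_{n+1}}<W$ at $q_n+W+3\varepsilon_2$. Therefore $|q_{n+1}-q_n-W|\le3\varepsilon_2$.

On $[n,n+1]$ put $d_n(t)=p(t)-q_n-W(t-n)$. By \eqref{shadow} and Lemma \ref{lem_front}(v), we have $\frac d{dt}|d_n|\le-|d_n|+\varepsilon_2$ while $|d_n|\le\rho_0$. If $|d_n(n)|\le8\varepsilon_2<\rho_0$, then $|d_n|\le8\varepsilon_2$ on $[n,n+1]$, and
\[
|d_{n+1}(n+1)|\le(8/e+1+3)\varepsilon_2\le8\varepsilon_2 .
\]
As $d_0(0)=0$, these bounds hold for all $n$. The lemma follows from \eqref{shadow}, the common modulus of continuity of the fields $u_A$, and the identity $u_A(0)=(W,0)$ for $A\in\mathcal A_0$.
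\end{proof}

\subsection{Proof of Theorem \ref{thm_one}}

\begin{proof}[Proof of Theorem \ref{thm_one}]
Fix $A_0\in\mathcal A_0$ and put $B=3/\gamma$. Take $\Lambda\ge\Lambda_0(B)$, large in terms of $C_0$ and the constants of Lemma \ref{lem_front}. Set $s_0=2\Lambda/\gamma$ and $r_0=e^{-s_0}\le\rho_0$. We will choose $\mu>0$ in terms of $r_0$, then $\varepsilon\in(0,r_0]$ in terms of $\mu$, and then $\delta$ from Lemma \ref{lem_follow}. Consider any data with
\begin{equation}\label{class}
0\notin\overline{\Omega_0},\qquad\Omega_0\subset A_0\cup\{x<0\},\qquad\int(1+y)|\omega_0-1_{A_0}|\,dz<\delta .
\end{equation}
The dilated vorticity $\omega(t,r_0z)$ also solves \eqref{euler}, and its strain is $\lambda(t,s+s_0)$. We check that it satisfies the hypotheses of Proposition \ref{prop_lyap}.

\smallskip
\emph{Condition (a).} Let $A$ be given by Lemma \ref{lem_follow} at time $t$. Evaluating the second component of \eqref{key} at $z=(0,r_0)$, for $\omega(t)$ and for $1_A$, gives $|\lambda(t,s_0)-\lambda_A(s_0)|\le2C_0+1$. By Lemma \ref{lem_front}(iv), $\Lambda\le\lambda(t,s_0)\le B\Lambda$.

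\smallskip
\emph{Condition (b).} For $0<\mu\le r_0/R$ consider, in the frame of $p(t)$, the region
\[
V=\{x>r_0/4,\ 0<y<r_0+\mu x\}.
\]
It contains the arc $\{|z|=r_0,\ x\ge y/2>0\}$, so it suffices to show that $\Omega_t\cap V=\emptyset$ for all $t$. A point of $A_0\cap V$ would have $x<R$, hence $y<2r_0$. Parts (ii), (iii) and (v) of Lemma \ref{lem_front} would then give
\[
2C_0r_0>W-U_{A_0}(x)\ge W-U_{A_0}(r_0/4)\ge\Lambda r_0/4,
\]
which is false for large $\Lambda$. So $\Omega_0\cap V=\emptyset$.

On the left side of $V$, \eqref{key}, \eqref{lip} and (a) give $v_1\le-(\Lambda-C)r_0/4+Cr_0<0$. On the upper side, let $\bar v=u_A-(W,0)$ with $A\in\mathcal A_0$. By Lemma \ref{lem_front}(i) and (ii),
\[
\bar v_2-\mu\bar v_1\ge\mu W/2\quad\text{if }x\ge R,\qquad
\bar v_2-\mu\bar v_1\ge r_0/C-C\mu\quad\text{if }x\le R .
\]
Fix $\mu$ so small that the second bound is also at least $\mu W/2$, and take $\varepsilon<\mu W/4$. Then $v_2-\mu v_1>0$ on the upper side at all times. So no particle enters $V$, and (b) holds.

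\smallskip
\emph{Condition (c).} A point of $\Omega_0$ with $x>0$ and $|z|=e^{-s}\le r_0$ lies in $A_0$. By Lemma \ref{lem_front}(iii) and (v), it satisfies $x<2C_0y/(\gamma s)<y/2$. In polar coordinates, this gives
\[
\int_{\{x>0,\ |z|<r_0\}}\kappa\omega_0\,dz\le C\int_{s_0}^\infty\frac{ds}{s^2}\le\frac12
\]
for large $\Lambda$.

\smallskip
Proposition \ref{prop_lyap} now applies. The dilated solution has $L^1$ norm at most $(|A_0|+1)r_0^{-2}$. By \eqref{PN} and \eqref{lip} it satisfies $(H_K)$, with one constant $K$ for all data in the class \eqref{class}.

It remains to find a smooth patch in this class whose dilate has a comb. Take a large $\alpha_0\ge\alpha_*(K)$. Construct the small patch of Section 3.4, now with $c=1/\pi$, and shrink it by the factor $r_0$. It lies in $\{x<0,\ |z|<3br_0\}$. For large $\alpha_0$, the integral of $1+y$ over the half disc $\{|z|\le4br_0\}$ is less than $\delta/4$. Choose finitely many disjoint closed discs in $A_0\cap\{|z|>4br_0\}$ that cover this set up to an error $\delta/4$ in the same weighted measure. The open set $A_0\cup\{x<0<y\}$ is connected, because every non-empty slice of $A_0$ meets $\{x<0\}$. Inside it, join the discs and the top side of the small patch by thin corridors, forming a tree and avoiding the comb rectangle, and round the corners. The result is a smooth patch $\Omega_0$ such that $1_{\Omega_0}$ satisfies \eqref{class} and $r_0^{-1}\Omega_0$ has a comb of depth $\alpha_0$.

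By Proposition \ref{prop_crit}, the perimeter of $r_0^{-1}\Omega_t$ is at least $\exp(e^{t/\pi}/t)$ for large $t$. Bounded times are treated as in Section 3.4. A final dilation makes the initial perimeter at most $20$ and changes only the constant $C$.
\end{proof}

\end{document}
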